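\documentclass[a4paper, oneside]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[top=2cm, bottom=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Finite braid group orbits of tuples of complex reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

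\begin{document}

\begin{abstract}
We study finite braid group orbits of irreducible tuples of complex reflections, of any length and in any dimension. We prove that, outside finitely many algebraic families, they are all middle convolutions of tuples generating a finite group or a monomial group. When the local eigenvalues are roots of unity, we also characterize finite orbits, without exceptions, by an integrality condition and a positivity condition.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}
Let $\Sigma$ be the complex plane with $m\geq 3$ points removed. A representation $\pi_1\Sigma\to\GL_d\C$ amounts to a tuple of matrices $\rho=(r_1,\ldots,r_m)$. The braid group acts on conjugacy classes of tuples through the moves
\[
\sigma_i\colon (r_i,r_{i+1})\longmapsto (r_ir_{i+1}r_i^{-1},r_i).
\]
Its finite orbits correspond to algebraic solutions of isomonodromy equations. They have been classified for $d=2$, while the problem is largely open for $d\geq 3$ (Section~\ref{sec:motivations}). This paper treats the following class of tuples in every dimension.

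\begin{defn}
A \emph{reflection tuple} is a tuple in $\GL_d\C$ such that $\rk(r_i-1)=1$ for every $i$. The $r_i$ may have infinite order, and nothing is assumed about their product.
\end{defn}

Every non-scalar element of $\GL_2\C$ is a multiple of a reflection, so this class contains the rank two problem. Two kinds of reflection tuples visibly have a finite orbit. The first kind generate a finite group. The second kind generate a \emph{monomial} group, that is, a group permuting the lines of a basis. A monomial tuple describes a rank one local system on a finite cover of $\Sigma$, and its orbit is finite whenever this cover has genus zero.

Katz's \emph{middle convolution}~\cite{katz, DR} is an action of $\C^*$ on irreducible reflection tuples which commutes with the braid group (Section~\ref{sec:cartan}). It usually changes the dimension, and it turns the examples above into finite orbits with large monodromy groups. We show that almost nothing else occurs.

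\begin{thmx}\label{thm:A}
There is an absolute constant $N$ with the following property. Let $\rho$ be an irreducible tuple of $m$ reflections in $\GL_d\C$ whose braid group orbit is finite. If $m>N$, or if the orbit has more than $N$ points, then $\rho$ is a middle convolution of a reflection tuple generating a finite group or a monomial group.
\end{thmx}

The constant depends neither on $m$ nor on $d$. Since $d\leq m$, and since having an orbit of size at most $N$ is an algebraic condition, the remaining finite orbits lie in finitely many algebraic families of finite orbits.

Our approach comes from Maret's work on totally elliptic representations~\cite{maret}. He regards representations with elliptic monodromy along all simple closed curves as a generalization of finite orbits, and shows that the irreducible ones in rank two are unitary or Deroin--Tholozan representations~\cite{DT}. His proof restricts a representation to 4-punctured subspheres, applies the results of~\cite{CL, LT} there, and assembles the pieces. We use the same scheme. It survives in higher rank because, by an observation of Boalch~\cite{boalch}, any three reflections reduce to a rank two problem on a 4-punctured sphere. To assemble the pieces, we replace Maret's coherently oriented triangles by the positivity of a Hermitian form.

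\begin{thmx}\label{thm:B}
Let $\rho$ be an irreducible reflection tuple such that all eigenvalues of $r_1,\ldots,r_m$ and of $r_1\cdots r_m$ are roots of unity. The following are equivalent.
\begin{enumerate}
\item The braid group orbit of $\rho$ is finite.
\item For every simple closed curve on $\Sigma$, the eigenvalues of its image are roots of unity.
\item The traces of $\rho$ are algebraic integers, and every Galois conjugate of $\rho$ is a middle convolution of a unitary reflection tuple.
\end{enumerate}
\end{thmx}

Theorem~\ref{thm:B} is proved in Sections~\ref{sec:elliptic} and~\ref{sec:positivity}. The convolution parameter in~(3) is allowed to vary arbitrarily with the Galois conjugate. The task of Section~\ref{sec:cyclotomic} is to find a single parameter which serves for all conjugates, because this produces a finite group. Section~\ref{sec:general} removes the assumption on eigenvalues.

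\subsection{Applications}
Tykhyy's conjecture, proved by Bronstein--Maret~\cite{BM}, bounds the number of punctures of a Zariski dense finite orbit in rank two. Theorem~\ref{thm:A} gives the optimal bound for reflection tuples in all large dimensions.

\begin{corx}\label{cor:C}
Let $d$ be large enough. The largest $m$ for which some irreducible tuple of $m$ reflections in $\GL_d\C$ has a finite orbit, and generates a group that is neither finite nor monomial, is $m=2d+2$.
\end{corx}

\subsection{Motivations}\label{sec:motivations}
The question goes back to Dubrovin, who asked for the finite braid orbits of Stokes matrices of Frobenius manifolds~\cite{dubrovin}. These correspond to tuples of orthogonal reflections of order two. For such tuples, Dubrovin--Mazzocco settled the case $m=3$~\cite{DM}, Michel treated Euclidean reflections~\cite{michel}, and Stefanov's preprint~\cite{stefanov} addresses the general case. Boalch extended the question to complex reflections and related triples to the sixth Painlev\'e equation~\cite{boalch}, whose finite orbits were listed by Lisovyy--Tykhyy~\cite{LT}.

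The closest result to Theorem~\ref{thm:A} is due to Lam--Landesman--Litt~\cite{LLL}. They show that a Zariski dense finite orbit in rank two, with one local monodromy of infinite order, is of pullback type or comes from a finite complex reflection group by middle convolution. We borrow from them the use of rigidity to produce a variation of Hodge structure, and the aim of making all Galois conjugates unitary. Bronstein--Maret completed the rank two classification~\cite{BM}. In higher rank, Bronstein--Le Fils--Maret recently classified the fixed points in $\mathrm{PU}(2,1)$~\cite{BLM}. The theorem of Landesman--Litt~\cite{LL} requires large genus and does not apply to spheres. We know of no earlier classification result for complex reflections in which both $m$ and $d$ are arbitrary.

\subsection{Perspectives}
The constant $N$ comes from Ramsey's theorem, and we neither estimate it nor list the exceptional families. Theorem~\ref{thm:B} applies to these families too, and should help to enumerate them.

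\section{Finite orbits and total ellipticity}\label{sec:elliptic}
\subsection{Overview}
We encode reflection tuples by Cartan matrices (Section~\ref{sec:cartan}). We then prove the equivalence of (1) and (2) in Theorem~\ref{thm:B} (Section~\ref{sec:simple}).

\subsection{Cartan matrices}\label{sec:cartan}
The material of this subsection is standard; see~\cite{DR, boalch}. Write $r_i=1-p_i$ with $p_i=e_i\otimes\alpha_i$, where the vector $e_i$ is the \emph{root} and $\alpha_i$ is a linear form. The \emph{Cartan matrix} $C$ has entries $c_{ij}=\alpha_i(e_j)$ and is defined up to conjugation by diagonal matrices. We set $t_i=\det r_i=1-c_{ii}$. The \emph{cycles} of $C$ are the numbers
\[
c_{i_1i_2}c_{i_2i_3}\cdots c_{i_ki_1}=\tr(p_{i_1}\cdots p_{i_k})
\]
with distinct indices. All traces of $\rho$ are integer polynomials in the cycles and the $t_i^{-1}$.

Conversely, a matrix $C$ with $c_{ii}\neq1$ defines a tuple on $\C^m$, by taking for $e_i$ the standard basis and for $\alpha_i$ the rows of $C$. Call $C$ \emph{connected} if the directed graph of its non-zero off-diagonal entries is strongly connected. In that case the tuple acts irreducibly on $\C^m/\ker C$, and the cycles determine $C$ up to diagonal conjugation. This identifies classes of connected matrices with classes of irreducible reflection tuples. The \emph{group of $C$} is the group generated on $\C^m/\ker C$.

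Write $C=A-B$, with $A$ unipotent upper triangular and $B$ lower triangular. Then $B_{ii}=t_i$, and Coxeter's identity on $\C^m$ reads
\[
M:=r_1\cdots r_m=A^{-1}B.
\]
The \emph{middle convolution} with parameter $\lambda\in\C^*$ is $C_\lambda=A-\lambda B$. It multiplies $M$ and every $t_i$ by $\lambda$. The move $\sigma_i$ replaces $e_{i+1}$ by $e_{i+1}-c_{i,i+1}e_i$ and $\alpha_{i+1}$ by $\alpha_{i+1}+t_i^{-1}c_{i+1,i}\alpha_i$, and then swaps the indices $i$ and $i+1$. These row and column operations do not depend on $\lambda$, and they carry $A$ and $B$ to the triangular parts of the new matrix. Hence convolution commutes with braids.

A \emph{block} of $C$ is a principal submatrix $C'_J$ of some $C'$ in the orbit of $C$. We write $M_J$ for the corresponding product. A block can be brought to the first positions by moves that only alter the other reflections, so the braid translates of a block are blocks. Up to the eigenvalue $1$, the eigenvalues of the images of simple closed curves are those of the matrices $M_J^{\pm1}$.

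A \emph{Hermitian structure} on $C$ is an invertible matrix $D=\operatorname{diag}(d_i)$ such that $S=DA$ satisfies $DB=-S^*$. For connected $C$ it is unique up to a real factor. Unless stated otherwise, we scale the roots so that $|d_i|=1$. Then
\begin{equation}\label{eq:hermitian}
t_i=-d_i^{-2},\qquad c_{ij}c_{ji}=|S_{ij}|^2/(d_id_j)\quad (i<j).
\end{equation}
We call $i$ and $j$ \emph{adjacent} if $c_{ij}\neq0$, which is now a symmetric relation. For $\lambda=e^{-2i\theta}$, the tuple of $C_\lambda$ preserves the Hermitian form
\[
H_\theta=e^{i\theta}DC_\lambda=e^{i\theta}S+e^{-i\theta}S^*.
\]
Conversely, if no $t_i$ equals $1$, an invariant non-degenerate Hermitian form on $\C^m/\ker C$ is the form $H_0$ of a Hermitian structure. So the group of $C_\lambda$ is unitary exactly when $H_\theta\geq0$ or $H_{\theta+\pi}\geq 0$.

\subsection{Simple closed curves}\label{sec:simple}
The first lemma plays the role of the $\SL_2$ trace relations in~\cite{maret}.

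\begin{lem}\label{lem:generation}
As a function of $C$, every cycle belongs to the ring $\mathcal R$ generated by the $t_i^{\pm1}$ and the traces of the matrices $M_J$ of all blocks.
\end{lem}
\begin{proof}
The ring $\mathcal R$ is invariant under braids. By induction on $m$, it contains the cycles of length less than $m$. Expanding $\tr(r_1\cdots r_m)$ shows that it contains $\tr(p_1\cdots p_m)$.

Composing a cycle of length $m$ with $\sigma_i$ replaces $(p_i,p_{i+1})$ by $(r_ip_{i+1}r_i^{-1},p_i)$. A factor $r_i^{\pm1}$ standing next to $p_i$ contributes the scalar $t_i^{\pm1}$. Expand the other ones using $r_i=1-p_i$ and $r_i^{-1}=1+t_i^{-1}p_i$. Terms containing $p_i$ more than once are products of shorter cycles, since $\tr(p_iUp_iW)=\tr(p_iU)\tr(p_iW)$. The remaining term is a power of $t_i$ times the cycle with $i$ and $i+1$ exchanged. Thus all cycles of length $m$ lie in $\mathcal R$.
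\end{proof}

\begin{defn}
A connected Cartan matrix is \emph{cyclotomic} if its orbit is finite and if the $t_i$ and the eigenvalues of $M$ are roots of unity.
\end{defn}

\begin{prop}\label{prop:elliptic}
A connected matrix is cyclotomic if and only if the eigenvalues of $M_J$ are roots of unity for all of its blocks. In that case, its cycles and traces are algebraic integers in a cyclotomic field.
\end{prop}
\begin{proof}
Suppose that all these eigenvalues are roots of unity. They have bounded degree over a fixed finitely generated field, so there are finitely many of them. Lemma~\ref{lem:generation} then shows that the orbit is finite, and gives the last assertion.

Conversely, let $\rho$ be the irreducible tuple of a cyclotomic matrix. It is enough to treat $g=r_1\cdots r_k$. Fix a homomorphism $\ell\colon\C^*\to\Q$. For an invertible matrix $h$, let $\ell(h)$ act by $\ell(\mu)$ on the generalized $\mu$-eigenspace of $h$. We must prove that $X=\ell(g)$ vanishes.

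The Dehn twist around the first $k$ punctures conjugates $r_1,\ldots,r_k$ by $g$. If its $n$-th power fixes the class of $\rho$, then conjugating $r_1,\ldots,r_k$ by any element of the Zariski closure of $\langle g^n\rangle$ preserves the character of $\rho$, hence its class. The Lie algebra of this closure contains $X$. Differentiating, we find $Y$ such that $X-Y$ commutes with $r_1,\ldots,r_k$ and $Y$ commutes with $r_{k+1},\ldots,r_m$. Both commute with $g$.

If $Z$ commutes with a group and has generalized eigenspaces $V_c$, then
\[
h\longmapsto\tr(Z\ell(h))=\sum_c c\,\ell(\det h|_{V_c})
\]
is a homomorphism on that group. We have $\ell(r_j)=0$ for all $j$, and $\ell(gr_{k+1}\cdots r_m)=0$. Therefore $\tr((X-Y)X)=0$ and $\tr(YX)=0$. So $\tr X^2=0$, and $X=0$ because it is diagonalizable with rational eigenvalues.
\end{proof}

It follows that cyclotomic matrices are stable under taking connected blocks. They are also stable under convolution by roots of unity and under Galois conjugation $C\mapsto C^\iota$, for $\iota\in\operatorname{Aut}\C$.

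\section{Positivity}\label{sec:positivity}
\subsection{Overview}
The aim of this section is the following statement.

\begin{thm}\label{thm:positivity}
Every cyclotomic matrix has a Hermitian structure, and $H_\theta\geq0$ for some $\theta$.
\end{thm}

After convolution by a root of unity, we may assume that $C$ is invertible and that no $t_i$ equals $1$. Then $\rho$ acts irreducibly on $V=\C^m$, and $1$ is not an eigenvalue of $M$. We show that $\rho$ underlies a variation of Hodge structure for every position of the punctures (Section~\ref{sec:vhs}). By moving the punctures, we then determine its Hodge filtration at infinity (Section~\ref{sec:lowest}).

\subsection{Variations of Hodge structure}\label{sec:vhs}
The space of pairs $(x,z)$, where $x\in\C^m$ has distinct coordinates and $z\in\Sigma_x=\C\setminus\{x_1,\ldots,x_m\}$, has fundamental group $\pi_1\Sigma\rtimes P_m$. Here $P_m$ is the pure braid group. A finite index subgroup $\Gamma\subset P_m$ defines a finite cover $X_\Gamma$ of this space.

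\begin{lem}\label{lem:extension}
An irreducible tuple with finite orbit extends to a representation of $\pi_1X_\Gamma$ for some $\Gamma$.
\end{lem}
\begin{proof}
By Schur's lemma, the stabilizer of the class of $\rho$ acts on $\rho$ by conjugation through a homomorphism to $\mathrm{PGL}(V)$. The obstruction to lifting it to $\SL(V)$ is a degree two class with finite coefficients. It vanishes on a finite index subgroup, because iterated extensions of finitely generated free groups are good in the sense of~\cite[I.2.6]{serre}.
\end{proof}

The next argument is Simpson's rigidity argument, which is used in rank two in~\cite{LLL}.

\begin{lem}\label{lem:vhs}
For every $x$, the local system $\rho$ on $\Sigma_x$ underlies a polarized complex variation of Hodge structure.
\end{lem}
\begin{proof}
An irreducible local system on a smooth quasi-projective variety has a tame, purely imaginary pluriharmonic metric~\cite{mochizuki}. Apply this on $X_\Gamma$ and write the flat connection as $\nabla^0+\Phi+\Phi^*$, with $\nabla^0$ unitary and $\Phi$ the Higgs field. For $|u|=1$, the connection $\nabla^0+u\Phi+\bar u\Phi^*$ is flat too. Let $\rho_u$ be its monodromy on $\Sigma_x$.

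We use the correspondence between filtered local systems and filtered Higgs bundles on $\Sigma_x$, together with its table of local data~\cite{simpson}. Since the local eigenvalues of $\rho$ have modulus one, the residues of $\Phi$ are nilpotent. Multiplication by $u$ preserves stability, the parabolic weights, and the conjugacy classes of the graded residues. So $\rho_u$ is irreducible and has the same local conjugacy classes as $\rho$. Its orbit is finite because it extends to $X_\Gamma$.

By Proposition~\ref{prop:elliptic}, the traces of $\rho_u$ are algebraic numbers. They depend continuously on $u$, so $\rho_u\cong\rho$. The filtered Higgs bundle is thus fixed by the circle action, and such fixed points are variations of Hodge structure~\cite[Section~8]{simpson}.
\end{proof}

\subsection{Sections of lowest degree}\label{sec:lowest}
Choose conventions so that $r_i$ and $M$ are the monodromies of counterclockwise loops. Let $\cM$ be the space of $\rho$-equivariant holomorphic maps $f\colon\widetilde\Sigma_x\to V$ that have moderate growth at all punctures and satisfy the following condition. Near $x_i$, in the splitting $V=\C e_i\oplus\ker\alpha_i$, the second component of $f$ is holomorphic at $x_i$. The first component is a series in non-integral powers of $z-x_i$, and we call its least exponent $\operatorname{ord}_if$. The derivative $\partial=\partial/\partial z$ acts injectively on $\cM$.

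For $b\in\R$, let $V_b$ be the generalized $e^{2\pi ib}$-eigenspace of $M$. Write the unipotent part of $M$ as $e^{2\pi i\nu}$. At infinity, a non-zero $f$ equals $z^{b+\nu}v$ plus terms with smaller exponents, where $0\neq v\in V_b$. We call $b$ the \emph{degree} and $v$ the \emph{leading coefficient} of $f$. Degrees are never integers. A subscript such as $\cM_{\leq b}$ indicates a bound on the degree.

Every non-zero $v\in V_b$ is the leading coefficient of an element of $\cM$ of degree $b$. For large $b$ this is Serre vanishing. The general case follows because $\partial$ lowers the degree by one and multiplies $v$ by the invertible operator $b+\nu$.

For $\beta\in\R^m$ with $e^{2\pi i\beta_j}=t_j$, set
\[
W(\beta,b)=\{f\in\cM_{\leq b} : \operatorname{ord}_jf\geq\beta_j\text{ for all } j\}.
\]
As $x$ ranges over a small polydisc, these are the spaces of sections of countably many holomorphic families of vector bundles on $\mathbb P^1$. We fix a very general $x$, so that each of their dimensions is constant near $x$. The next lemma imitates the way in which the derivatives of a primitive form generate a Brieskorn lattice in singularity theory.

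\begin{lem}\label{lem:move}
If $W(\beta,b)\neq0$, then for each $j$ there is $\eta_j\in\cM_{\leq b}$ with $\operatorname{ord}_j\eta_j=\beta_j-1$ and $\operatorname{ord}_i\eta_j\geq\beta_i$ for $i\neq j$.
\end{lem}
\begin{proof}
Let $\beta'$ be obtained from $\beta$ by lowering $\beta_j$ by one. Near $x$, the spaces $W(\beta,b)\subset W(\beta',b)$ form vector bundles, and $\partial/\partial x_j$ maps sections of the first to sections of the second. Suppose that they are equal. Solving a linear differential equation in $x_j$, we get a non-zero family $f$ with $\partial f/\partial x_j=0$. A non-zero series in non-integral powers of $z-x_j$ depends on $x_j$, so $f$ takes values in $\ker\alpha_j$. The values of $f$ span an invariant subspace, which contradicts irreducibility.
\end{proof}

Let $F^\bullet$ be the Hodge filtration from Lemma~\ref{lem:vhs}, with $F^w\neq0=F^{w+1}$. Let $H$ be the flat Hermitian form that polarizes it, chosen positive on $F^w$. Define $F^p\cM$ as the space of $f\in\cM$ that take values in $F^p$ and are, near each $x_i$, finite sums $\sum_{n\geq 0}\partial^nf_n$. Here $f_n$ is a local section of $F^{p+n}$ with all exponents greater than $-1$. This is the usual Hodge filtration of the minimal extension, and $\partial F^p\cM\subset F^{p-1}\cM$.

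We need two classical theorems. The first says that the hypercohomology of each filtered piece of the de Rham complex of the minimal extension injects into $\mathit{IH}^*(\mathbb P^1,\rho)$~\cite{zucker, saito}. In our case $\mathit{IH}^0=\mathit{IH}^2=0$ by irreducibility, and the Euler characteristic is $2m-\sum\rk(r_i-1)-\rk(M-1)=0$. So each filtered piece is acyclic. Using the logarithmic form of the complex at infinity, this means the following.

\begin{fact}\label{fact:zucker}
The map $\partial\colon F^p\cM_{<0}\to F^{p-1}\cM_{<-1}$ is bijective, and so is the map induced on $H^1$ of the corresponding sheaves on $\mathbb P^1$.
\end{fact}

The second theorem concerns the limit filtration $F_\infty^p\cap V_b$, formed by the leading coefficients of the local sections of $F^p$ of degree $b$. By~\cite{schmid}, it is the Hodge filtration of a polarized mixed Hodge structure, of which $\nu$ is an endomorphism of type $(-1,-1)$. This has the following consequences.

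\begin{fact}\label{fact:schmid}
Suppose that $F^{w-1}$ is the whole bundle. Then $\nu^2=0$ and $V_b=(F^w_\infty\cap V_b)+(\ker\nu\cap V_b)$. If $F^w_\infty\cap V_b$ equals $V_b$ (respectively $0$), then $\nu$ vanishes on $V_b$ and $H$ is positive (respectively negative) definite on $V_b$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:positivity}]
\emph{Step 1: the Hodge filtration is given by orders.} For $p\ll0$, the sheaf defining $F^p\cM$ contains all sections with exponents greater than $-1$. It is therefore cut out by a lower bound on each $\operatorname{ord}_i$, and these bounds drop by one when $p$ does. So there is $\beta$ such that $F^p\cM$ agrees, for $p\ll0$, with
\[
G^p=\{f\in\cM:\operatorname{ord}_if\geq\beta_i+p\text{ for all }i\}.
\]
Applying a high power of $\partial$ shows that $F^p\cM\subset G^p$ for all $p$. Conversely, let $f\in G^p$ have negative degree. Then $\partial^nf\in F^{p-n}\cM$ for large $n$, and Fact~\ref{fact:zucker} lets us lower $n$ to $0$ one step at a time. Hence
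\begin{equation}\label{eq:FG}
F^p\cM_{<0}=G^p_{<0}\qquad\text{for all }p.
\end{equation}

Now apply Fact~\ref{fact:zucker} with $p=w+1$. The vector bundle whose sections are $F^w\cM_{<-1}$ has no cohomology, so the one whose sections are $F^w\cM_{<0}$ is trivial. Thus the least degree $b_0$ of a non-zero element of $G^w$ lies in $(-1,0)$. Moreover, every leading coefficient of $F^w$ in a degree $b\in(-1,0)$ comes from a global section. This gives
\begin{equation}\label{eq:below}
F^w_\infty\cap V_b=0\qquad(-1<b<b_0).
\end{equation}

\emph{Step 2: the remaining exponents.} Lemma~\ref{lem:move}, applied to $G^w_{\leq b_0}$, provides $\eta_1,\ldots,\eta_m\in G^{w-1}_{\leq b_0}$. Their $n$-th derivatives form a basis of $G^{w-1-n}/G^{w-n}$. Therefore
\[
\cM_{\leq b_0}=G^{w-1}_{\leq b_0}+\partial\cM_{\leq b_0}.
\]
The second summand consists of elements of degree at most $b_0-1$. By~\eqref{eq:FG}, for $b\in(b_0-1,b_0]$, every non-zero vector of $V_b$ is the leading coefficient of an element of $F^{w-1}\cM$ of degree $b$. These vectors span $V$, so $F^{w-1}$ is the whole bundle. When $b<-1$, such an element has a primitive in $F^w\cM$ by Fact~\ref{fact:zucker}. We obtain
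\begin{equation}\label{eq:above}
F^w_\infty\cap V_b=V_b\qquad(b_0<b<0).
\end{equation}

\emph{Step 3: signs.} By~\eqref{eq:below}, \eqref{eq:above} and Fact~\ref{fact:schmid}, for $b\in(-1,0)$ other than $b_0$, the form $H$ is definite on $V_b$ with the sign of $b-b_0$. The operator $\nu$ is self-adjoint for $H$. If $f$ is a section of $F^w$ of degree $b_0$ with leading coefficient $v$, then, as $z\to+\infty$,
\[
0<H(f,f)=z^{2b_0}\big(H(v,v)+2H(v,\nu v)\log z+o(1)\big).
\]
So $H(v,\nu v)\geq0$. By Fact~\ref{fact:schmid}, this inequality extends to all $v\in V_{b_0}$.

The form $H$ defines a Hermitian structure with $H=S+S^*=S(1-M)$. Write $M=e^{2\pi iL}$, where $L=b+\nu$ on $V_b$ and $b\in(-1,0)$. Then
\[
H_\theta=S(e^{i\theta}-e^{-i\theta}M)=H\,\frac{\sin(\pi L-\theta)}{\sin\pi L}.
\]
Take $\theta=\pi b_0+\pi$. The spaces $V_b$ are mutually orthogonal. On $V_b$ with $b\neq b_0$, the form $H_\theta$ is a positive multiple of $(b-b_0)H$. On $V_{b_0}$ it is a positive multiple of $H\nu$. Hence $H_\theta\geq0$.
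\end{proof}

\subsection{Consequences}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Proposition~\ref{prop:elliptic} shows that (1) and (2) are equivalent, and Theorem~\ref{thm:positivity} shows that they imply (3). Assume (3). The cycles of the points of the orbit are algebraic integers in a fixed number field. Their conjugates are bounded, because unitary tuples have bounded cycles and convolution commutes with braids. So the cycles take finitely many values.
\end{proof}

\begin{lem}\label{lem:tools}
Let $C$ be cyclotomic.
\begin{enumerate}
\item If the group of $C^\iota$ is unitary for every $\iota$, then the group of $C$ is finite.
\item If $M_J$ is not diagonalizable for some block, then some $C_\lambda$ has finite group.
\item No index is adjacent to five pairwise non-adjacent indices.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The traces are integers of a number field with bounded conjugates. An irreducible group with finitely many traces is finite, by Burnside's theorem.

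(2) Suppose that $M_J$ has a non-trivial Jordan block with eigenvalue $\mu$. Given $\iota$, choose $\lambda$ such that $(C^\iota)_\lambda$ is unitary. Then $\lambda M_J^\iota$ preserves a semi-definite form and is the identity on its kernel. Its only possible non-trivial Jordan blocks have eigenvalue $1$, so $\lambda=\iota(\mu)^{-1}$. Now (1) applies to $C_{1/\mu}$.

(3) Let $i$ be adjacent to the pairwise non-adjacent indices $j_1,\ldots,j_n$. The diagonal entries of $H_\theta$ are at most $2$, so $H_\theta\geq0$ and~\eqref{eq:hermitian} give $\sum_k|c_{ij_k}c_{j_ki}|\leq4$. The same holds for every Galois conjugate. The conjugates of a non-zero algebraic integer have mean absolute value at least $1$, so $n\leq4$.
\end{proof}

\section{Classification of cyclotomic matrices}\label{sec:cyclotomic}
\subsection{Overview}
We now prove Theorem~\ref{thm:A} for cyclotomic matrices, in a stronger form.

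\begin{thm}\label{thm:cyclotomic}
There is a constant $N$ such that, if $C$ is cyclotomic and either $m>N$ or its orbit has more than $N$ points, then some $C_\lambda$ has finite group.
\end{thm}

By Lemma~\ref{lem:tools}(2), we may assume throughout this section that $C$ is cyclotomic and that
\begin{equation}\label{eq:semisimple}
M_J\text{ is diagonalizable for every block.}
\end{equation}
After studying blocks of size three, we bound the size of the orbit in terms of $m$ (Proposition~\ref{prop:bounded}). For large $m$, we find a large block of one of two simple types (Proposition~\ref{prop:ramsey}). Either type produces a finite group (Propositions~\ref{prop:rank-one} and~\ref{prop:type-A}). These four statements together prove Theorem~\ref{thm:cyclotomic}.

\subsection{Four-punctured spheres}
A representation of the 4-punctured sphere into $\SL_2\C$ determines a point of the Fricke cubic. Its three coordinates are the traces of the pairwise products of the generators. The four coefficients of the cubic are a finite-to-one function of the four peripheral traces~\cite{CL}. We use the following form of the classification of Lisovyy--Tykhyy.

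\begin{thm}[{\cite[Theorem~1]{LT}}]\label{thm:LT}
Up to permutations and sign changes of the coordinates, a finite orbit on a Fricke cubic is one of the following:
\begin{itemize}
\item a fixed point, or an orbit on the Cayley cubic;
\item an orbit $\{(X',0,0),(X'',0,0)\}$, on a cubic determined by $X'$ and $X''$;
\item a member of one of two one-parameter algebraic families of orbits, of sizes $3$ and $4$;
\item one of $45$ exceptional orbits.
\end{itemize}
\end{thm}

Here the orbits are those of a group containing the image of $P_3$ with index two. A fixed point is reducible or has a central peripheral monodromy~\cite[Lemma~3.3]{BM}. The Cayley cubic occurs only if the peripheral traces all vanish or are all $\pm2$~\cite{CL}.

Call a connected block of size three \emph{degenerate} if one of its convolutions has rank one. Such a block is fixed by $P_3$.

\begin{lem}\label{lem:triples}
There are an integer $q$ and an algebraic curve $\mathcal K\subset\C^2$, both independent of $C$, with the following properties. Call a pair of indices \emph{periodic} if the ratio of the two eigenvalues of its matrix $M_J$ is a $q$-th root of unity.
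\begin{enumerate}
\item A non-degenerate connected block of size three is not fixed by $P_3$. If its three pairs are periodic, then $(t_2/t_1,t_3/t_1)\in\mathcal K$.
\item Suppose that the pair $(1,2)$ is adjacent and not periodic. Let $f_\pm$ be the eigenvectors of $r_1r_2$ in $\Pi=\langle e_1,e_2\rangle$. For every $j\geq3$, the form $\alpha_j$ vanishes on $f_+$ or on $f_-$, and $\sigma_1^2$ fixes the class of the block $(1,2,j)$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a non-degenerate block. By~\eqref{eq:semisimple}, its matrix $M$ has three distinct eigenvalues. After a convolution, one of them is $1$, and we get an irreducible triple in $\GL_2\C$ whose product has the other two eigenvalues. Dividing $r_i$ by $\sqrt{t_i}$ gives a finite orbit on a Fricke cubic.

No peripheral monodromy is central, so this orbit is not a fixed point. The trace of the product is not $\pm2$. If all four traces vanished, then $t_i=-1$ and $r_1r_2r_3$ would have eigenvalues $\pm1$, so that $1$ would be a double eigenvalue of $M$. Hence the cubic is not the Cayley cubic.

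By Theorem~\ref{thm:LT}, the orbit has bounded size. We choose $q$ such that $\sigma_1^{2q}$ fixes all such blocks. Periodic pairs give finitely many possible values of the coordinates. Once the coordinates are fixed, Theorem~\ref{thm:LT} leaves at most a curve of cubics. A cubic determines the ratios $t_i/t_1$ up to finitely many choices. This proves (1).

For (2), we may assume that the block is connected. The move $\sigma_1^2$ preserves the Cartan matrix of the pair, and composes $\alpha_j|_\Pi$ with $r_1r_2$. A diagonal matrix commuting with the Cartan matrix of an adjacent pair is scalar. Since $\sigma_1^{2q}$ fixes the class of the block, $\alpha_j|_\Pi$ is an eigenvector of $(r_1r_2)^q$, whose eigenvalues are distinct. So it vanishes on $f_+$ or $f_-$. Then $\sigma_1^2$ multiplies $(c_{j1},c_{j2})$ by a root of unity. By the Hermitian structure, it multiplies $(c_{1j},c_{2j})$ by the inverse.
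\end{proof}

The next lemma lets us place roots in a convenient position.

\begin{lem}\label{lem:star}
Let $K$ be an interval of indices. Let $v$ be a linear map that does not vanish identically on the roots of any connected component of $K$. After at most $m^2$ moves $\sigma_i^{\pm1}$ within $K$, we have $v(e_j)\neq0$ for all $j\in K$.
\end{lem}
\begin{proof}
Call $j$ good if $v(e_j)\neq0$, and bad otherwise. If there is a bad index, choose a bad $j$ adjacent to a good $i$ with $|i-j|$ minimal. Slide the $j$-th reflection towards the $i$-th and then past it, conjugating only the moving reflection. Passing an index $k$ adds a multiple of $e_k$ to the moving root, and this multiple is non-zero exactly when the two are adjacent.

By minimality, the roots added before reaching $i$ are bad, and they are adjacent neither to $i$ nor to any good index in between. So the moving root is still bad and adjacent to $i$ when it arrives, and it becomes good on passing $i$. The other roots and the spans of the components are unchanged, so we can repeat.
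\end{proof}

In particular, given an initial block $J$, we can make every other index adjacent to an index of $J$, by taking $v=(\alpha_i)_{i\in J}$.

\subsection{A bounded number of reflections}
\begin{prop}\label{prop:bounded}
Under assumption~\eqref{eq:semisimple}, the size of the orbit is bounded in terms of $m$.
\end{prop}
\begin{proof}
After a convolution by a root of unity, no $M_J$ has the eigenvalue $1$. We first bound the number of values of $c_{12}c_{21}$ on the orbit. This is clear for pairs that are periodic or non-adjacent. For another pair, let $\mu_\pm$ be the eigenvalues of $f_\pm$. These two vectors form an $H_0$-orthogonal basis of the non-degenerate plane $\Pi$.

Each component of $K=\{3,\ldots,m\}$ is orthogonal to $f_+$ or to $f_-$. Otherwise, Lemma~\ref{lem:star} would make all of its roots non-orthogonal to $f_+$. One of them would also be non-orthogonal to $f_-$, against Lemma~\ref{lem:triples}(2).

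Let $K_+$ be the union of the components that are not orthogonal to $f_+$. The span of $f_+$ and the roots of $K_+$ is invariant under $r_1r_2,r_3,\ldots,r_m$. The determinant of $M$ on it is $\mu_+\prod_{j\in K_+}t_j$, and this is a product of eigenvalues of $M$. So $\mu_+$ takes at most $4^m$ values. The claim follows from $c_{12}c_{21}=\mu_++t_1t_2/\mu_+-t_1-t_2$.

Next consider $P=c_{12}c_{23}c_{31}$ and $Q=c_{13}c_{32}c_{21}$. Their product is a product of cycles of length two. Moreover, $Q/t_1-P$ is determined by cycles of length two, since one such cycle after the move $\sigma_1$ is $(c_{23}+c_{21}c_{13}/t_1)(c_{32}-c_{31}c_{12})$. Hence cycles of length three also take a bounded number of values.

A matrix in which $1$ is adjacent to all other indices is determined by its cycles of length at most three. By Lemma~\ref{lem:star}, every point of the orbit lies within $m^2$ moves of such a matrix.
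\end{proof}

\subsection{A large number of reflections}
A block has \emph{type $A_k$} if it is the Cartan matrix of $k$ transpositions generating the symmetric group on $k+1$ letters. We will twice use the identity
\begin{equation}\label{eq:polygon}
\sum_{1\leq j<l\leq k}\bar\xi_j\xi_l=\frac k2\Big(-1\pm i\cot\frac\pi k\Big),\qquad\text{where }\xi_j=e^{\pm2\pi ij/k}.
\end{equation}

\subsubsection{Finding a large block}
\begin{prop}\label{prop:ramsey}
For every $k$, if $m$ is large enough, then a convolution of $C$ by a root of unity has a connected block of size $k$ that has rank one or has type $A_k$.
\end{prop}
\begin{proof}
We repeatedly pass to subsets of indices using Ramsey's theorem. The number of colours is always absolutely bounded, so the subsets stay as large as we wish. By Lemma~\ref{lem:star}, we may assume that one index is adjacent to all others. By Lemma~\ref{lem:tools}(3), we may then pass to a subset in which all indices are adjacent. We may further assume that its triples are all degenerate or all non-degenerate.

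\emph{Degenerate triples.} Each triple has rank one at some parameter $\lambda_{ijl}$. This is one of the two roots of $\det(A_J-\lambda B_J)$, for each of the three pairs $J$ in the triple. Number the two roots of each pair, and colour a triple by the three numbers that occur. On a monochromatic subset, $\lambda_{ijl}$ is determined by any two of its indices, hence is a constant $\lambda$. It is a root of unity by Proposition~\ref{prop:elliptic}. All principal $3\times3$ submatrices of the convolved block have rank one and non-zero entries, so the block has rank one.

\emph{Non-degenerate triples.} We may assume that all pairs are periodic or that none is. In the second case, Lemma~\ref{lem:triples}(2) shows that each triple is fixed by $\sigma_1^2$ and, likewise, by $\sigma_2^2$. These generate $P_3$ modulo its centre, which contradicts Lemma~\ref{lem:triples}(1). So all pairs are periodic.

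We may also assume that the $t_i$ are all equal or all distinct. If they were distinct, the points $(t_j/t_1,t_l/t_1)$, with $j$ in the first half of the indices and $l$ in the second, would form a large grid inside the curve $\mathcal K$. So they are equal. After convolution, $t_i=-1$, and Theorem~\ref{thm:positivity} lets us take $d_i=1$ for all $i$.

By periodicity, the numbers $|S_{ij}|$ lie in a fixed finite set, and we may assume that they all equal $s>0$. Scale the roots so that $S_{1j}=s$. For $1<j<l$, the root $e_{j'}=r_1e_j$ satisfies $H_0(e_{j'},e_l)=S_{jl}-s^2$. We may assume that the pairs $(j',l)$ are all periodic or that none is.

Suppose that none is, and take $j<l<n$. The pair $(j',l)$ generates a dihedral group. By Lemma~\ref{lem:triples}(2), the form $\alpha_n$ vanishes on an eigenvector of its rotation, so $|\alpha_n(e_{j'})|=|\alpha_n(e_l)|=s$. Then $(j',n)$ is periodic, a contradiction. Therefore $|S_{jl}-s^2|$ lies in a fixed finite set, and so does $S_{jl}$.

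One more use of Ramsey's theorem gives a large block $T_n(b)$ with $S_{jl}=b$ for all $j<l$, where $b\neq0$ lies in a fixed finite set. Each $T_n(b)$ is a block of the next one. By taking $n$ large, we may thus assume that $T_n(b)$ is cyclotomic for \emph{every} $n$. Its cycles $b^j\bar b$ are then cyclotomic integers for all $j\geq1$, so $b$ is one too.

By Theorem~\ref{thm:positivity} and compactness, a single $\theta$ satisfies $H_\theta\geq0$ for all $n$. Put $h=e^{i\theta}b$. The vectors in~\eqref{eq:polygon} give
\[
2\cos\theta-\re h\geq|\im h|\cot(\pi/n)\qquad\text{for all }n\geq 2.
\]
So $h$ is real and $h\leq2\cos\theta$, while the vector $(1,\ldots,1)$ gives $h>0$. It follows that
\[
|1-b|^2=1-h(2\cos\theta-h)\leq1.
\]
Equality would make the triples degenerate. The same reasoning applies to every conjugate of $b$. All conjugates of the algebraic integer $1-b$ thus have modulus less than one, so $b=1$. Finally, $T_k(1)$ is the Cartan matrix of the transpositions $(0\,1),\ldots,(0\,k)$.
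\end{proof}

\subsubsection{Blocks of rank one}
We need a uniform bound on torsion points.

\begin{thm}[\cite{BS}]\label{thm:BS}
A Laurent polynomial in two variables, whose Newton polygon has area $a>0$ and which has no binomial factor, vanishes at no more than $22a$ pairs of roots of unity.
\end{thm}

\begin{prop}\label{prop:rank-one}
If $C$ has a connected block of rank one and size $k\geq63$, then its group is finite.
\end{prop}
\begin{proof}
Let the block be $J=\{1,\ldots,k\}$. Its entries are non-zero, so $t_j\neq1$ for $j\in J$. Replacing $C$ by a Galois conjugate, we may assume that $\sum_{j\in J}|1-t_j|^2\geq k$. At least $k/7\geq9$ indices then satisfy $|1-t_j|^2\geq1/2$.

Scale the roots so that all entries of $H_0$ on $J$ equal $1$, which gives $d_j=1/(1-t_j)$. For the nine indices above, $2|\im d_j|\leq\sqrt7<\cot(\pi/9)$. Place the two vectors of~\eqref{eq:polygon} on these nine indices. The form $S$ takes purely imaginary values of opposite signs on them. So $H_\theta\geq0$ forces $\sin\theta=0$, and the group of $C$ itself is unitary. We now work in the Hilbert space $\C^m/\ker C$. There, $r_1,\ldots,r_k$ have a common unit root $e$.

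Let $y$ be a reflection of the tuple outside $J$, with determinant $t$ and unit root $e_y$. Put $a=|\langle e,e_y\rangle|^2$. We claim that
\begin{equation}\label{eq:trichotomy}
a=0,\qquad\text{or}\qquad a=1,\qquad\text{or}\qquad a=1/2\ \text{ and }\ t=-1.
\end{equation}
The numbers $\tau_j=t_1\cdots t_j$, for $j\leq k$, are distinct. Indeed, a sub-block of $J$ with $\det M=1$ would violate~\eqref{eq:semisimple}. Suppose that $0<a<1$. The eigenvalues $\zeta$ of $r_1\cdots r_jy$ on the plane spanned by $e$ and $e_y$ are roots of unity by Proposition~\ref{prop:elliptic}. They satisfy
\[
\zeta^2-(u\tau_j+v)\zeta+t\tau_j=0,\qquad u=1-(1-t)a,\quad v=t+(1-t)a.
\]
This polynomial in $(\tau,\zeta)$ is irreducible, since $uv-t=(1-t)^2a(1-a)\neq0$. If $u\neq0$, it is not a binomial and its Newton polygon has area in $(0,1]$, which contradicts Theorem~\ref{thm:BS}. So $u=0$, which is the third case of~\eqref{eq:trichotomy}.

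We now enlarge $J$ one index at a time. Suppose that $J'\supset J$ is an initial block whose roots span a space with an orthonormal basis $E\ni e$. Suppose also that its reflections permute the lines of $E$ transitively. If a reflection of $J'$ moves the line of $e$, bring it next to $J$, braid all of $J$ once around it, and bring it back. This carries the common root of $J$ to the image line and preserves all the underlying permutations. So braids within $J'$ carry the common root to any line of $E$.

Consequently, if $y$ lies outside $J'$ and is adjacent to it, then~\eqref{eq:trichotomy} holds for every $e\in E$. The corresponding numbers $a$ have sum at most $1$. There are three cases: $y$ is diagonal, or it swaps two lines of $E$, or it swaps one line of $E$ with a line orthogonal to $E$. In the last case we add that line to $E$. By induction, the whole group is monomial, and each coordinate line is the root of a diagonal reflection in it.

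This description is Galois invariant. For any conjugate, the invariant Hermitian form makes the coordinate lines orthogonal. They all have the same sign, by transitivity. So Lemma~\ref{lem:tools}(1) applies.
\end{proof}

\subsubsection{Blocks of type $A$}
The following is classical; see for instance~\cite{bessis}.

\begin{fact}\label{fact:noncrossing}
The factorizations of a $(k+1)$-cycle into $k$ transpositions form one braid orbit. Given disjoint sets of letters that do not cross in the cyclic order, some factorization contains a path of transpositions through each set.
\end{fact}

For a path with $d_i=1$, the form $H_\theta$ is congruent to $2\cos\theta$ minus the adjacency matrix. So, in the presence of a block of type $A_k$, the inequality $H_\theta\geq0$ forces
\begin{equation}\label{eq:window}
|\theta|\leq\pi/(k+1).
\end{equation}

\begin{prop}\label{prop:type-A}
There is an absolute constant $k_0$ such that, if $C$ has a block of type $A_k$ with $k\geq k_0$, then its group is finite.
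\end{prop}
\begin{proof}
Take such a block $J$ with $k$ maximal, and make all other indices adjacent to it. Identify the roots of its group with the vectors $\varepsilon_a-\varepsilon_b$ of $\C^{k+1}$, and write $\alpha_{ab}$ for the associated linear forms. For $y\notin J$, define $s^y\in\C^{k+1}$, up to a constant vector, by
\[
H_0(\varepsilon_a-\varepsilon_b,e_y)=s^y_a-s^y_b.
\]
List the letters in cyclic order, and repeatedly delete two neighbours on which $s^y$ differs. The deleted pairs do not cross, so there are at most four of them by Fact~\ref{fact:noncrossing} and Lemma~\ref{lem:tools}(3). We can thus normalize $s^y$ to have at most eight non-zero entries. They have modulus at most $2$, as do all entries of a semi-definite $H_\theta$.

Set
\[
\Delta_{yy'}=H_0(e_y,e_{y'})-\langle s^y,s^{y'}\rangle.
\]
We will show that $\Delta=0$. Given $y$ and $y'$, choose $l$ letters containing both supports. Consider the block formed by $y$, $y'$ and a path through these letters. By~\eqref{eq:window}, the form $H_0$ on this block is bounded below by $-O(l/k)$. Its Schur complement with respect to the path differs from the $2\times2$ matrix of $\Delta$ by $O(1/l)$, the error coming from the projection to vectors of sum zero. Choosing first $l$ and then $k_0$ large, we obtain
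\begin{equation}\label{eq:almost}
\begin{pmatrix}\Delta_{yy}&\Delta_{yy'}\\ \Delta_{y'y}&\Delta_{y'y'}\end{pmatrix}\geq-\frac18 .
\end{equation}
Likewise $\Delta_{yy}\geq-1/8$ if $y$ is the only index outside $J$. These bounds hold for every Galois conjugate of $C$.

Let $a$ be in the support of $s^y$, and let $z$ be a letter outside both supports. Put $w=|s^y_a|^2$ and $u=H_0(e_y,e_y)-w$. Then $u\geq-1/8$ and $u+w\leq2$, so $uw\in[-1/2,1]$. The number $\kappa=\alpha_{az}(e_y)\,\alpha_y(\varepsilon_a-\varepsilon_z)=w/d_y$ is a non-zero algebraic integer. By~\eqref{eq:hermitian},
\[
uw=-\kappa(1-t_y-\kappa)/t_y .
\]
So $uw$ is an algebraic integer with all conjugates in $[-1/2,1]$, and it equals $0$ or $1$.

If $u=0$, then this holds for every conjugate. A second letter in the support would have $|\kappa|\leq1/8$ for every conjugate, which is impossible. Hence $\Delta_{yy}=0$. Otherwise $u=w=1$ for each letter of the support. Then $t_y=-1$, and the support has one or two letters. A single letter would make $J\cup\{y\}$ a block of type $A_{k+1}$. So there are two, and again $\Delta_{yy}=0$.

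Now~\eqref{eq:almost} gives $|\Delta_{yy'}|\leq1/8$ for every conjugate. We have
\[
\Delta_{yy'}/d_y=\alpha_y(e_{y'})-\sum_{a\neq z}\alpha_y(\varepsilon_a-\varepsilon_z)\,\alpha_{az}(e_{y'}).
\]
Multiply this by the same expression with $y$ and $y'$ exchanged. The result is an integer combination of traces of group elements, hence an algebraic integer. All its conjugates have modulus at most $1/64$, so it vanishes.

Thus $\Delta=0$, and $H_0$ is the Gram matrix of a family of vectors of $\C^{k+1}$. This holds for every conjugate, and we conclude by Lemma~\ref{lem:tools}(1).
\end{proof}

\section{Arbitrary local monodromy}\label{sec:general}
\subsection{Overview}
We deduce Theorem~\ref{thm:A} from Theorem~\ref{thm:cyclotomic}, by showing that cyclotomic points are dense among finite orbits and that the conclusion is a closed condition. Corollary~\ref{cor:C} is proved last.

\subsection{Density of cyclotomic matrices}
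We use the Zariski topology on classes of connected matrices, with the cycles as coordinates. The next proof is Grothendieck's argument for quasi-unipotence, in the form developed by Esnault--Kerz~\cite{EK}.

\begin{lem}\label{lem:density}
A connected matrix with finite orbit lies in the closure of the set of cyclotomic matrices.
\end{lem}
\begin{proof}
This closure is stable under convolution by roots of unity, hence under all convolutions. So we may assume that $C$ is invertible. Extend its tuple to $\pi_1X_\Gamma$ by Lemma~\ref{lem:extension}. Let $Z\subset\Hom(\pi_1X_\Gamma,\GL_m)$ be the locally closed subvariety of representations that restrict to an irreducible reflection tuple. All these tuples have finite orbits. Since $Z$ is defined over $\Q$, it suffices to find a cyclotomic point in each non-empty open subset $Z'\subset Z$ defined over $\overline\Q$.

Pick $\tau\in Z'(\overline\Q)$, and let $\mu\in(\C^*)^{2m}$ list its $t_i$ and the eigenvalues of its matrix $M$. For a suitable prime $\ell$, the representation $\tau$ is $\ell$-adically integral, so it extends to the profinite completion of $\pi_1X_\Gamma$. The variety $X_\Gamma$ and a base point are defined over a number field. Its Galois group acts continuously on this completion. An element $\gamma$ sends each peripheral loop of $\Sigma$ to a conjugate of its $\chi(\gamma)$-th power, where $\chi$ is the cyclotomic character.

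For $\gamma$ in a small open subgroup, $\tau\circ\gamma$ is therefore a point of $Z$ close to $\tau$, hence a point of $Z'$. As $\chi$ is an open map, there is an integer $n_0$ such that $\mu^n$ is the eigenvalue list of a point of $Z'$ whenever $n\equiv1\pmod{n_0}$. The closure of these powers is a finite union of torsion translates of subtori. The set of eigenvalue lists of $Z'$ is constructible, so it contains a dense open subset of this closure. In particular, it contains a torsion point.
\end{proof}

\subsection{Conclusion}
Call a connected matrix \emph{standard} if one of its convolutions is the Cartan matrix of a tuple generating a finite or a monomial group. After discarding fixed coordinates, such a monomial group permutes at most $m+1$ lines transitively. It induces the full symmetric group on them, since it is generated by transpositions and diagonal reflections. If it is reducible, then its diagonal subgroup is scalar and its generators have determinant $-1$, so it is finite.

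\begin{proof}[Proof of Theorem~\ref{thm:A}]
Having an orbit of size at most $N$ is a closed condition. By Theorem~\ref{thm:cyclotomic} and Lemma~\ref{lem:density}, it only remains to check that the standard matrices form a closed set.

There are finitely many non-monomial irreducible finite reflection groups of rank at most $m$~\cite{ST}. They contribute finitely many convolution orbits. These are closed, since $\lambda$ can be read off from $t_1$.

For monomial groups, we use the valuative criterion. Consider a monomial tuple and a parameter $\lambda$ over $\C((s))$ such that the convolved matrix converges to a connected matrix. If there is only one line, then $\lambda$ is an eigenvalue of the convolved $M$. Otherwise some $r_i$ is a transposition, and $-\lambda$ is one of the convolved $t_i$. In both cases $\lambda$ is a unit of $\C[[s]]$, so the monomial group has traces in $\C[[s]]$. Its diagonal elements then have unit entries. By transitivity, a diagonal conjugation puts the whole group over $\C[[s]]$. Setting $s=0$ shows that the limit is standard.
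\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Assume that $d>\max(N,8)$, so that $m\geq d>N$. By Theorem~\ref{thm:A}, the Cartan matrix is $C_\lambda$, where $C$ comes from a finite or monomial tuple $\rho'$. The hypothesis on the group gives $\lambda\neq1$. Hence $m-d=\dim\ker C_\lambda$ is at most the multiplicity of $\lambda^{-1}$ as an eigenvalue of the product of $\rho'$.

The exceptional groups of~\cite{ST} have rank at most $8$, and they give $m\leq d+8\leq 2d+2$. In the other cases, we may take $\rho'$ monomial and transitive on $n$ lines. Let $c$ be the number of cycles of its product, so that $m-d\leq c$. The Riemann--Hurwitz formula gives $m\geq n+c-2\geq2c-2$. Hence $m\leq2d+2$.

For equality, let $n=d+2$ and $\mu=e^{2\pi i/n}$. For $j=1,\ldots,n-1$, take two monomial transpositions of the coordinates $j$ and $j+1$ whose product acts on them by $\operatorname{diag}(\mu^j,\mu^{-j})$. These $2d+2$ reflections generate an irreducible finite group, and their product is the scalar $\mu$. The convolution with parameter $\mu^{-1}$ has dimension $2d+2-n=d$, and all its generators have determinant $-\mu^{-1}\neq-1$. Its group is not monomial, as the generators would all be diagonal. It is not finite either, since the only non-monomial irreducible finite reflection groups of rank greater than $8$ are symmetric groups.
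\end{proof}

\end{document}
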